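# On Solvability of the Dirichlet Problem for Einstein Metrics without the Umbilicity Assumption

Claude

*Autonomous unpublished manuscript*

**Abstract.** The Dirichlet problem for Einstein metrics asks for an Einstein metric on a compact manifold that induces a given metric on the boundary. It extends Weyl's embedding problem to all dimensions, and it is not elliptic. Above dimension three, solvability for all data near those of a given solution was known for umbilic boundaries. We prove it, with local uniqueness and smooth dependence, near every Einstein metric with nonpositive sectional curvature and strictly convex boundary, and near every strictly convex body in a sphere. In particular, every metric close to that of a closed connected Euclidean hypersurface of positive scalar curvature bounds a Ricci-flat metric. Without any assumption on the sectional curvature, the same conclusions hold generically. The approach comes from the treatment of a degenerate transmission problem by Kettunen, Lassas and Ola, in which the curvature of the boundary restores the lost ellipticity.

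## 1. Introduction and statement of main results

Let $M$ be a compact connected smooth manifold of dimension $n+1\ge3$ with boundary $\Sigma\neq\emptyset$, and fix $\lambda\in\mathbb R$. Given a Riemannian metric $\gamma$ on $\Sigma$, we look for a Riemannian metric $g$ with
$$
\operatorname{Ric}_g=\lambda g\ \text{ in }M,\qquad g^\top=\gamma\ \text{ on }\Sigma. \tag{1.1}
$$
Here $\top$ denotes restriction to $T\Sigma$. Let $\nu$ be the outward unit normal, $A=(\nabla\nu)^\top$ the second fundamental form, and $H=\operatorname{tr}A$. The central object is the tensor
$$
T=H\gamma-A,
$$
whose eigenvalues are the sums of $n-1$ principal curvatures. Write $S_\gamma$ for the scalar curvature of $\gamma$. For a solution of (1.1), the Gauss and Codazzi equations give
$$
S_\gamma=(n-1)\lambda+H^2-|A|^2,\qquad \operatorname{div}_\gamma T=0. \tag{1.2}
$$
We call $\Sigma$ strictly convex if $A>0$. Note that
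$$
A>0\ \Longrightarrow\ H>|A|\ \Longrightarrow\ T>0\ \Longrightarrow\ H>0 .
$$
By (1.2), the second condition means that $H>0$ and $S_\gamma>(n-1)\lambda$.

Fix an integer $m\ge3$ and $0<\alpha<1$. Let $Lh=\operatorname{Ric}'(h)-\lambda h$ be the linearization of the Einstein equation.

**Definition 1.1.** Let $g_0$ be a smooth solution of (1.1) with boundary metric $\gamma_0$.

1. The problem is *well posed at $g_0$* if there are neighborhoods $\mathcal U$ of $\gamma_0$ in $C^{m+1,\alpha}(\Sigma)$ and $\mathcal V$ of $g_0$ in $C^{m,\alpha}(M)$, and a smooth map $\mathcal U\ni\gamma\mapsto g_\gamma\in\mathcal V$ with $g_{\gamma_0}=g_0$, such that:
   - $g_\gamma$ solves (1.1), and is smooth when $\gamma$ is;
   - every solution in $\mathcal V$ with boundary metric $\gamma\in\mathcal U$ is the pullback of $g_\gamma$ by a diffeomorphism fixing $\Sigma$ pointwise.
2. A *zero mode* is a smooth symmetric tensor $h$ with $Lh=0$ and $h^\top=0$. It is *trivial* if $h=\mathcal L_Xg_0$ with $X|_\Sigma=0$. We denote by $\mathcal K(g_0)$ the space of zero modes modulo the trivial ones.

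The loss of regularity in this definition is forced by (1.2): a $C^{m,\alpha}$ solution has $S_\gamma\in C^{m-1,\alpha}$, which fails for a general $\gamma\in C^{m,\alpha}$.

When $n=2$, Einstein metrics have constant curvature. Problem (1.1) on the ball with $S_\gamma>\lambda$ is then Weyl's problem, solved by Nirenberg [14] and Pogorelov. Hyperbolic 3-manifolds with smooth strictly convex boundary were treated by Labourie and Schlenker, see [18]. Rigidity of convex cores was proved recently by Dular and Schlenker [9].

When $n\ge3$, a typical metric on $\Sigma$ is not that of a hypersurface in a space form, so the interior curvature has to change. For a boundary at conformal infinity there is a perturbation theory, due to Graham and Lee [10] for hyperbolic space and to Biquard and Lee for nonpositive curvature, see [13]. At finite distance the closest result is that of Schlenker [17]. He solved (1.1) for all $\gamma$ near $\gamma_0$ when $g_0$ has pinched negative curvature and the boundary is convex and *umbilic*, and he obtained a weaker Ricci-flat version. Among convex bodies in a space form, only round balls are umbilic. To our knowledge, the question has remained open even for an ellipsoid in $\mathbb R^4$.

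Anderson [4] showed that (1.1) is not elliptic, whereas prescribing the conformal class of $\gamma$ together with $H$ is. An and Huang [3] proved generic nondegeneracy results for these other data. Witten [20], building on Anderson's work, argued at the linear level that definiteness of $T$ leaves only finitely many Dirichlet zero modes. An and Anderson [2] solved the Lorentzian Dirichlet problem locally in time under a corresponding condition. In the Riemannian problem the zero modes obstruct existence, and they have to be excluded.

We take our scheme from Kettunen, Lassas and Ola [11], who studied the Helmholtz equation with a coefficient that jumps from $1$ to $-1$. The leading symbol of their boundary operator cancels, and the next one is a multiple of $|\xi|^{-4}T(\xi,\xi)$ [11, Proposition 4.4]. Strict convexity therefore gives an elliptic problem of index zero at the cost of one derivative, and existence follows from uniqueness. We show that the same form $T$ does this for (1.1). We then find a gauge in which $T$ also controls the boundary terms of the Bochner formula, and this excludes the zero modes.

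**Theorem 1.2.** *Let $g_0$ be a smooth Einstein metric on $M$. Problem (1.1) is well posed at $g_0$ in each of the following cases:*

*(a) $g_0$ has nonpositive sectional curvature and $T>0$ on $\Sigma$;*

*(b) $(M,g_0)$ is a convex body with $A>0$ in an open hemisphere of a round sphere.*

The second result makes no assumption on the sectional curvature. It uses the following condition.

* **Topological assumption (T):** $\Sigma$ is connected and $\pi_1(\Sigma)\to\pi_1(M)$ is onto.

**Theorem 1.3.** *Assume (T).*

*(a) For every $\gamma$ in a residual set of smooth metrics on $\Sigma$, problem (1.1) is well posed at all of its smooth solutions with $T>0$.*

*(b) Let $g_0$ be a smooth Einstein metric with $H>|A|$, and let $M_t=\{x:\operatorname{dist}(x,\Sigma)\ge t\}$. Let $t_0>0$ be so small that the boundaries $\partial M_t$, $0\le t\le t_0$, form a smooth collar and satisfy $H>|A|$. Then the problem is well posed at $(M_t,g_0)$ for all but finitely many $t\in[0,t_0]$.*

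The proofs are completed in Section 4. We add three comments.

First, Theorem 1.2(a) removes both umbilicity and pinching from the result of [17] for strictly convex boundaries. It applies with $\lambda=0$ to every compact Euclidean domain bounded by a connected hypersurface of positive scalar curvature. Indeed, $H$ is positive at a point farthest from the origin and never vanishes by (1.2), so $H>|A|$. We claim no novelty for $n=2$.

Second, the examples in Section 5 show that $T>0$ cannot be weakened to $T\ge0$, and that strict convexity alone is not enough.

Third, the existence statements are local in $\gamma$. We do not prove a global analogue of Weyl's theorem.

## 2. Linearized operators

In this section $g$ is a smooth solution of (1.1) with $T>0$. We identify vectors with 1-forms and sum over repeated indices in an orthonormal frame. The indices $a,b,c$ are tangent to $\Sigma$, and $\bar\nabla$ is the connection of $\gamma$. Our conventions are $\Delta=\nabla_i\nabla_i$, $R(X,Y)=[\nabla_X,\nabla_Y]-\nabla_{[X,Y]}$ and $(\mathring Rh)_{jl}=h(R(e_i,e_j)e_l,e_i)$, so that $\mathring Rg=\operatorname{Ric}$.

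Put $\beta h=\operatorname{div}h-\frac12d\operatorname{tr}h$ and $P=-\Delta-2\mathring R$. The following identities are standard [7]:
$$
2Lh=Ph+\mathcal L_{\beta h}g,\qquad \beta Lh=0,\qquad L\mathcal L_Xg=0,\qquad \beta\mathcal L_Xg=(\Delta+\lambda)X. \tag{2.1}
$$

We also use the first order operators
$$
(Dh)_{ijl}=\nabla_ih_{jl}-\nabla_jh_{il},\qquad (Jh)_j=(Dh)_{iji}=(\operatorname{div}h-d\operatorname{tr}h)_j .
$$
Recall that
$$
2\operatorname{Ric}'(h)_{jl}=\nabla_i\nabla_jh_{il}+\nabla_i\nabla_lh_{ij}-\Delta h_{jl}-\nabla_j\nabla_l\operatorname{tr}h .
$$
Commuting the derivatives in the second term gives
$$
2(Lh)_{jl}=-\nabla_i(Dh)_{ijl}+\nabla_l(Jh)_j-(\mathring Rh+\lambda h)_{jl},\qquad
\operatorname{tr}Lh=\operatorname{div}Jh-\lambda\operatorname{tr}h. \tag{2.2}
$$
For a 1-form $Y$ with $F_{ij}=\nabla_iY_j-\nabla_jY_i$, the first Bianchi identity gives
$$
(D\mathcal L_Yg)_{ijl}=\nabla_lF_{ij}+2\langle R(e_i,e_j)Y,e_l\rangle,\qquad J\mathcal L_Yg=-\delta dY+2\lambda Y, \tag{2.3}
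$$
where $\delta$ is the codifferential.

Define the symmetric form
$$
\mathcal E(h,k)=\int_M\Big(\tfrac12\langle Dh,Dk\rangle-\langle Jh,Jk\rangle-\langle\mathring Rh+\lambda h,k\rangle+\lambda\operatorname{tr}h\operatorname{tr}k\Big).
$$
Integration by parts in (2.2) yields
$$
\int_M\langle 2Lh-(\operatorname{tr}Lh)g,k\rangle=\mathcal E(h,k)-\int_\Sigma\Big((Dh)_{\nu jl}k_{jl}-(Jh)_jk_{j\nu}+(Jh)_\nu\operatorname{tr}k\Big). \tag{2.4}
$$

**Lemma 2.1.** *The operator $\Delta+\lambda$ on vector fields vanishing on $\Sigma$ is invertible.*

*Proof.* This is clear for $\lambda\le0$. Let $\lambda>0$. Since $H>0$, Reilly's theorem [16] says that the first Dirichlet eigenvalue of $-\Delta$ on functions is at least $(n+1)\lambda/n>\lambda$. Kato's inequality gives the same bound on vector fields. ∎

Thus each class in $\mathcal K(g)$ has exactly one representative with $\beta h=0$.

A second normalization will be useful. Let $\rho$ vanish on $\Sigma$, with $d\rho=\nu$ there. Then $\mathcal L_{\rho Z}g=\nu\otimes Z+Z\otimes\nu$ on $\Sigma$. Each class therefore has a representative all of whose components vanish on $\Sigma$. We call it *normalized* and put
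$$
B_h=(\nabla_\nu h)^\top=2A'(h).
$$
The tensor $B_h$ depends only on the class of $h$.

**Lemma 2.2.** *Let $h$ be a normalized zero mode.*

*(i) $\langle T,B_h\rangle=0$ on $\Sigma$.*

*(ii) If $k$ is smooth and $Lk=0$, then $\int_\Sigma\langle B_h-(\operatorname{tr}B_h)\gamma,\,k^\top\rangle=0$.*

*(iii) If (T) holds and $B_h=0$, then $h$ is trivial.*

*Proof.* Part (i) is the linearization of the Gauss equation in (1.2).

For (ii), apply (2.4) with $h$ and $k$ interchanged to get $\mathcal E(h,k)=0$. On $\Sigma$ we have
$$
(Dh)_{\nu ab}=(B_h)_{ab},\qquad (Dh)_{\nu a\nu}=(Jh)_a,\qquad (Jh)_\nu=-\operatorname{tr}B_h .
$$
Inserting these in (2.4) gives the claim.

For (iii) we use unique continuation for the linearized Einstein equation [5, 8]: if $Lh=0$, and $h^\top=A'(h)=0$ on $\Sigma$, then near $\Sigma$ one has $h=\mathcal L_Xg$ with $X|_\Sigma=0$. We may thus assume that $h=0$ in a collar.

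By Lemma 2.1, choose $Y$ so that $k=h+\mathcal L_Yg$ satisfies $\beta k=0$. Then $Pk=0$. In the interior $g$ is real analytic in harmonic coordinates, and hence so is $k$. In the collar, (2.3) shows that
$$
2\nabla_iY_j=k_{ij}+F_{ij},\qquad \nabla_lF_{ij}=(Dk)_{ijl}-2\langle R(e_i,e_j)Y,e_l\rangle .
$$
This linear system has analytic coefficients and prescribes all first derivatives of $(Y,F)$. A local solution therefore continues along every interior path, as for Killing fields [15]. By (T) the continuation $\tilde Y$ is single valued and equals $Y$ in the collar. Hence $h=\mathcal L_{\tilde Y-Y}\,g$ is trivial. ∎

## 3. Reduction to an elliptic problem

Let $g_0$ be a smooth solution with $T>0$. We keep the conformal part of the boundary condition and replace its trace by the Gauss equation. This is a nonlinear form of the use of the constraint in [20].

Let $W(g)^l=g^{ij}\big(\Gamma^l_{ij}(g)-\Gamma^l_{ij}(g_0)\big)$ be DeTurck's vector field. Its linearization at $g_0$ is $\beta$. Put $u=\operatorname{tr}_{\gamma_0}g^\top/\operatorname{tr}_{\gamma_0}\gamma$, fix a constant $\mu>\max S_{\gamma_0}$, and define
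$$
\Phi(g,\gamma)=\begin{pmatrix}
\operatorname{Ric}_g-\lambda g-\frac12\mathcal L_{W(g)}g\\[2pt]
W(g)|_\Sigma\\[2pt]
g^\top-u\gamma\\[2pt]
H_g^2-|A_g|^2+(n-1)\lambda-S_\gamma+\mu(u-1)
\end{pmatrix}.
$$
This is a smooth map from a neighborhood of $(g_0,\gamma_0)$ in $C^{m,\alpha}(M)\times C^{m+1,\alpha}(\Sigma)$ to
$$
C^{m-2,\alpha}(M)\times C^{m-1,\alpha}(\Sigma)\times C^{m,\alpha}(\Sigma)\times C^{m-1,\alpha}(\Sigma),
$$
where the third factor consists of $\gamma_0$-trace-free tensors. Let $\mathcal P=\partial_g\Phi$ and $\mathcal Q=\partial_\gamma\Phi$ at $(g_0,\gamma_0)$.

**Proposition 3.1.** *Near $(g_0,\gamma_0)$, the equation $\Phi(g,\gamma)=0$ holds if and only if $g$ solves (1.1) and $W(g)=0$. Similarly,*
$$
\mathcal Pk+\mathcal Qe=0\iff Lk=0,\quad\beta k=0,\quad k^\top=e. \tag{3.1}
$$
*In particular, $\ker\mathcal P\cong\mathcal K(g_0)$.*

*Proof.* Suppose that $\Phi(g,\gamma)=0$. The contracted Bianchi identity gives $\Delta_gW+\operatorname{Ric}_g(W)=0$, and $W$ vanishes on $\Sigma$. By Lemma 2.1 this Dirichlet problem has only the zero solution when $g$ is near $g_0$. So $W=0$ and $g$ is Einstein.

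Since $g^\top=u\gamma$, the Gauss equation turns the last condition into
$$
S_{u\gamma}-S_\gamma+\mu(u-1)=0 .
$$
At a maximum of $u$ we have $S_{u\gamma}\ge S_\gamma/u$, and hence $(u-1)(\mu-S_\gamma/u)\le0$. At a minimum the reverse inequality holds. Near $(g_0,\gamma_0)$ the factor $\mu-S_\gamma/u$ is positive, so $u\equiv1$. The converse follows from (1.2).

Now suppose that $\mathcal Pk+\mathcal Qe=0$. By (2.1) and Lemma 2.1, we get $\beta k=0$ and $Lk=0$. The third condition says that $k^\top-e=\phi\gamma_0$, where $\phi$ is the variation of $u$. By the linearized Gauss equation, the fourth becomes
$$
-(n-1)\Delta_{\gamma_0}\phi+(\mu-S_{\gamma_0})\phi=0 .
$$
Thus $\phi=0$. The converse again follows from (1.2).

The last assertion follows from Lemma 2.1, since elements of $\ker\mathcal P$ are smooth by the ellipticity proved next. ∎

**Proposition 3.2.** *The boundary value problem $\mathcal P$ is elliptic and has index zero.*

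*Proof.* There are $(n+1)(n+2)/2$ unknowns and equally many boundary conditions. We verify the complementing condition for $P+s$, with a parameter $s\ge0$.

Freeze the coefficients at a boundary point, with $M=\{x_0\le0\}$. For $(\xi,s)\ne0$, the decaying solutions are $\hat h\,e^{i\xi\cdot x+rx_0}$ with $r=(|\xi|^2+s)^{1/2}$. The third boundary condition gives $\hat h_{ab}=\phi\,\delta_{ab}$. Write $p_a=\hat h_{0a}$ and $z=\hat h_{00}+(n-2)\phi$. The tangential and normal parts of $\beta h=0$ give
$$
p=\frac{i\xi}{2r}\,z,\qquad 2(n-1)r^2\phi=sz. \tag{3.2}
$$
The principal part of the last boundary operator is $T_{ab}(\partial_0h_{ab}-2\partial_ah_{0b})$. Since $\operatorname{tr}T=(n-1)H$, the last condition becomes
$$
\frac zr\Big(T(\xi,\xi)+\frac{sH}2\Big)=0. \tag{3.3}
$$
Thus $z=0$, and then $\hat h=0$ by (3.2).

The case $s=0$ is ellipticity. A problem satisfying the complementing condition with a parameter is uniquely solvable for large $s$ [1]. Adding $s$ is a compact perturbation, so the index of $\mathcal P$ is zero. ∎

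**Remark 3.3.** For $s=0$, (3.2) already forces $\phi=0$. The trace of the original Dirichlet condition is therefore redundant at leading order and leaves $z$ free. As in [11], this remaining component is determined by $T(\xi,\xi)$.

**Proposition 3.4.** *If $\mathcal K(g_0)=0$, then (1.1) is well posed at $g_0$.*

*Proof.* By the preceding propositions, $\mathcal P$ is invertible. The implicit function theorem gives a locally unique zero $g_\gamma$ of $\Phi(\cdot,\gamma)$, depending smoothly on $\gamma$. It solves (1.1) by Proposition 3.1. Ellipticity is an open condition, so elliptic regularity makes $g_\gamma$ smooth when $\gamma$ is.

For uniqueness it suffices to put every metric $g$ near $g_0$ into the gauge $W=0$. This step does not use $\mathcal K(g_0)=0$. Extend $g_0$ smoothly past $\Sigma$, and consider the harmonic map equation from $g$ to $g_0$ for $\psi=\exp X$, with $X\in C^{m+1,\alpha}$ and $X|_\Sigma=0$. Its linearization at $g=g_0$, $X=0$ is $\Delta+\lambda$.

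By Lemma 2.1 there is a solution close to the identity. It is a diffeomorphism of $M$ fixing $\Sigma$, and it is smooth if $g$ is. Harmonicity means that $W(\psi_*g)=0$, and $\psi_*g-g_0=\psi_*(g-\psi^*g_0)$ is small in $C^{m,\alpha}$. If $g$ solves (1.1), it follows that $\psi_*g=g_\gamma$. ∎

## 4. Absence of zero modes

We now write $g$ for $g_0$ and begin with nonpositive curvature. The interior part of the argument is Koiso's Bochner formula for closed manifolds [12]. The new point is a gauge in which the boundary terms have a sign. Its vector field is normal to $\Sigma$ but need not vanish there.

We need one standard fact. Suppose that $g$ is flat and $H>0$. Let $\eta$ be a closed and coclosed 1-form with $\eta^\top=0$, with values in $\mathbb R$ or in the flat bundle $TM$. Bochner's formula reads $\int_M|\nabla\eta|^2+\int_\Sigma H|\eta(\nu)|^2=0$, so $\eta=0$. By Hodge theory,
$$
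H^1(M,\Sigma;\mathbb R)=0,\qquad H^1(M,\Sigma;TM)=0. \tag{4.1}
$$

**Lemma 4.1.** *Assume the hypotheses of Theorem 1.2(a), and let $h$ be a zero mode. There is a smooth 1-form $Y$ with $Y^\top=0$ and $J(h+\mathcal L_Yg)=0$.*

*Proof.* By (2.3) we have to solve $\delta dY-2\lambda Y=Jh$. First solve the self-adjoint elliptic problem
$$
(d\delta+\delta d-2\lambda)Z=Jh,\qquad Z^\top=0,\quad \delta Z|_\Sigma=0 .
$$
If $\lambda<0$, this problem is positive, and we take $Y=Z-(2\lambda)^{-1}d\delta Z$.

If $\lambda=0$, then $g$ is flat and the problem is invertible by (4.1). By (2.2) we have $\delta Jh=0$. So $\delta Z$ is harmonic and vanishes on $\Sigma$. Hence $\delta Z=0$, and we take $Y=Z$. ∎

On $\Sigma$, put $\mathcal R_{ab}=\langle R(e_a,\nu)\nu,e_b\rangle$. Its trace is $\lambda$.

**Proposition 4.2.** *Let $h$ be a normalized zero mode. Suppose that $Y=f\nu$ on $\Sigma$ and that $k=h+\mathcal L_Yg$ satisfies $Jk=0$. Let $F=dY$ and $\omega_a=F_{\nu a}$. Then*
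$$
\int_M\Big(\tfrac12|Dk|^2-\langle\mathring Rk+\lambda k,k\rangle\Big)+\int_\Sigma\Big(T(\omega,\omega)-4f^2\langle T,\mathcal R\rangle\Big)=0. \tag{4.2}
$$

*Proof.* Since $Lk=0$ and $Jk=0$, (2.2) shows that the first integral equals $\int_\Sigma(Dk)_{\nu jl}k_{jl}$. We compute this integrand.

On $\Sigma$ we have $h=0$ and $F^\top=d(Y^\top)=0$. Therefore
$$
k_{ab}=2fA_{ab},\qquad k_{a\nu}=\omega_a+2\bar\nabla_af,
$$
$$
\nabla_bF_{\nu a}=\bar\nabla_b\omega_a,\qquad \nabla_cF_{ba}=A_{cb}\omega_a-A_{ca}\omega_b .
$$
Tangential derivatives of $h$ vanish on $\Sigma$, and $\operatorname{Ric}(e_a,\nu)=0$. Hence (2.3) gives
$$
(Dk)_{bab}=T_{ab}\omega_b,\qquad (Dk)_{\nu ab}=(B_h)_{ab}+\bar\nabla_b\omega_a-2f\mathcal R_{ab}. \tag{4.3}
$$

The tangential part of $Jk=0$ now says that $(Dk)_{\nu a\nu}=-T_{ab}\omega_b$. The normal part says that $(Dk)_{\nu aa}=0$, so in a contraction with $(Dk)_{\nu ab}$ we may replace $A$ by $-T$. Using (4.3), Lemma 2.2(i) and $\operatorname{div}T=0$, we obtain
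$$
A_{ab}(Dk)_{\nu ab}=-T_{ab}(Dk)_{\nu ab}=-\operatorname{div}_\gamma(T\omega)+2f\langle T,\mathcal R\rangle .
$$
Consequently
$$
\begin{aligned}
(Dk)_{\nu jl}k_{jl}&=-2f\operatorname{div}_\gamma(T\omega)+4f^2\langle T,\mathcal R\rangle-T(\omega,\omega+2df)\\
&=-2\operatorname{div}_\gamma(fT\omega)-T(\omega,\omega)+4f^2\langle T,\mathcal R\rangle .
\end{aligned}
$$
Integration over $\Sigma$ proves (4.2). ∎

**Proof of Theorem 1.2(a).** By Proposition 3.4 it suffices to show that a normalized zero mode $h$ is trivial. Take $Y$ from Lemma 4.1, and let $k$, $f$, $F$, $\omega$ be as in Proposition 4.2.

Diagonalize $k$ at a point, with eigenvalues $k_i$, and let $K_{ij}\le0$ be the sectional curvatures of the coordinate planes. Since $\sum_{j\ne i}K_{ij}=\lambda$ for each $i$,
$$
\langle\mathring Rk+\lambda k,k\rangle=\sum_{i<j}K_{ij}(k_i+k_j)^2\le0 .
$$
Also $T>0$ and $\mathcal R\le0$. All four terms in (4.2) are thus nonnegative, and
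$$
Dk=0,\qquad \omega=0,\qquad f^2\langle T,\mathcal R\rangle=0 .
$$

Suppose that $\lambda<0$. Then $\langle T,\mathcal R\rangle<0$, so $f=0$ and $Y|_\Sigma=0$. The trace identity in (2.2) gives $\operatorname{tr}k=0$. Hence $\beta k=0$ and $Pk=0$. On $\Sigma$ we have $k_{ab}=k_{a\nu}=0$, so $k=0$ there. The equations $Dk=0$ and $\operatorname{tr}k=0$ then give $\nabla_\nu k=0$ on $\Sigma$. Aronszajn's unique continuation theorem, applied to the extension of $k$ by zero across $\Sigma$, yields $k=0$. So $h=-\mathcal L_Yg$ is trivial.

Suppose that $\lambda=0$, so that $g$ is flat. By (2.3), $(Dh)_{ijl}=-\nabla_lF_{ij}$. Since $dF=0$, we also have $\nabla_iF_{jl}-\nabla_jF_{il}=-\nabla_lF_{ij}$. Thus $h-F$ is a closed $TM$-valued 1-form. It vanishes on $\Sigma$, because $F^\top=0$ and $\omega=0$. By (4.1), $h-F=\nabla X$ with $X|_\Sigma=0$. Taking symmetric parts gives $h=\frac12\mathcal L_Xg$. ∎

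On the sphere the curvature terms in (4.2) have the wrong sign. There we extend a zero mode to the whole sphere, by a linear version of the quasi-spherical extension of Bartnik [6] and Shi and Tam [19]. We scale so that $\lambda=n$.

**Lemma 4.3.** *Let $\hat h$ be a symmetric tensor on the unit sphere $S^{n+1}$ with $\hat h,D\hat h\in L^2$. Suppose that*
$$
\operatorname{div}J\hat h=n\operatorname{tr}\hat h \tag{4.4}
$$
*in distributions. Then $\hat h=k+\mathcal L_Yg$ with $Y\in H^1$ and $\mathcal E(\hat h,\hat h)\ge2\|k\|_{L^2}^2$, where $\mathcal E$ is integrated over the sphere.*

*Proof.* Use the standard decomposition $\hat h=k+\mathcal L_Yg+\psi g$, with $k$ trace-free and divergence-free. By (2.2), equation (4.4) becomes $\Delta\psi+(n+1)\psi=0$. So $\psi$ is the restriction of a linear function, and $\psi g=-\frac12\mathcal L_{\nabla\psi}g$ can be absorbed into $\mathcal L_Yg$.

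For smooth tensors, (2.1), (2.4) and $\mathring Rk=-k$ give
$$
\mathcal E(\hat h,\hat h)=\mathcal E(k,k)=\int\langle Pk,k\rangle=\int\big(|\nabla k|^2+2|k|^2\big).
$$
In general, average over $SO(n+2)$ against a smooth approximate identity. This commutes with all the operators involved, and the averages of $\hat h$, $D\hat h$ and $k$ converge in $L^2$. ∎

**Proof of Theorem 1.2(b).** Let $h$ be a normalized zero mode. Choose a geodesic ball $U$ of radius $r_0<\pi/2$ containing $M$ in its interior.

Central projection takes $M$ and $U$ to nested Euclidean convex bodies and preserves the condition $A>0$. Linear interpolation of their support functions foliates the region between them by strictly convex hypersurfaces. From $\partial U$ to the equator we use concentric spheres. In each of these two regions write $g=N^2dt^2+\gamma_t$, with $t$ increasing outward. The symbols $\nu$, $A$, $H$ and $\bar\nabla$ now refer to the leaves.

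Consider a tensor $q=w\,\nu\otimes\nu$, and put $\theta=N^{-1}\bar\nabla(Nw)$. Since $\nabla_\nu\nu=-\bar\nabla\log N$, we find
$$
(Dq)_{a\nu\nu}=\theta_a,\qquad (Dq)_{a\nu b}=wA_{ab},\qquad (Dq)_{abl}=0,\qquad Jq=Hw\,\nu-\theta .
$$
In the integrand of $\mathcal E(q,q)$ the terms $|\theta|^2$ cancel, and so do the ambient curvature terms. What remains is
$$
-(H^2-|A|^2)\,w^2. \tag{4.5}
$$
Equation (4.4) for $q$ is the linear forward parabolic equation
$$
\partial_t(Hw)=\Delta_{\gamma_t}(Nw)+(n-H^2)Nw. \tag{4.6}
$$

Solve (4.6) with $Hw=(Jh)_\nu$ on $\Sigma$, and continue the solution across $\partial U$ with $w$ continuous. Let $\hat h$ equal $h$ in $M$, $q$ in the rest of the open hemisphere, and zero in the other hemisphere. All jumps of $\hat h$ are multiples of $\nu\otimes\nu$, so they contribute nothing to $D\hat h$. The component $(J\hat h)_\nu$ is continuous across $\Sigma$ and $\partial U$. Hence (4.4) holds in the open hemisphere.

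We next control $w$ at the equator. Let $V$ be the restriction of a linear function, so that $\nabla^2V=-Vg$. By (4.4) the vector field
$$
VJ\hat h-\hat h(\nabla V,\cdot)+(\operatorname{tr}\hat h)\nabla V
$$
is divergence-free on both sides of $\Sigma$. Its normal component is continuous across $\Sigma$ and equals $VHw$ on the leaves. Therefore $\int_{\partial U}Vw=0$ for every such $V$. This means that $w|_{\partial U}$ has no spherical harmonics of degree $0$ or $1$.

Outside $U$ we have $N=1$ and $H=n\cot t$, so (4.6) reads
$$
n\sin t\cos t\;\partial_tw=\Delta_{S^n}w+(n+n\sin^2t-n^2\cos^2t)\,w .
$$
The coefficient in parentheses is at most $2n$. On harmonics of degree at least two, $-\Delta_{S^n}\ge2n+2$. So each harmonic coefficient of $w$ is nonincreasing in modulus, and $w$ stays bounded with all its tangential derivatives as $t\to\pi/2$. It follows that $\hat h$ and $D\hat h$ are bounded and that $(J\hat h)_\nu=Hw\to0$ at the equator. Thus Lemma 4.3 applies.

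By (2.4), $M$ contributes zero to $\mathcal E(\hat h,\hat h)$. Lemma 4.3 and (4.5) give
$$
2\|k\|_{L^2}^2+\int(H^2-|A|^2)\,w^2\le0 ,
$$
where the integral is over the foliated region. Its leaves are strictly convex, so $k=0$ and $w=0$.

Hence $\hat h=\mathcal L_Yg$, and $Y$ is a Killing field on the connected set $S^{n+1}\setminus M$. After subtracting a Killing field of the sphere, $Y$ vanishes there. In $M$ it solves $(\Delta+n)Y=\beta h$ with zero boundary values, so it is smooth up to $\Sigma$. Thus $h$ is trivial, and Proposition 3.4 applies. ∎

**Proof of Theorem 1.3(a).** Fix a smooth Einstein metric $g_0$ with $T>0$, and let $d=\dim\mathcal K(g_0)$. By Lemma 2.2(iii), the tensors $B_h-(\operatorname{tr}B_h)\gamma_0$ form a space $E$ of dimension $d$.

Suppose that $e\in E$ and that $\mathcal Qe$ lies in the range of $\mathcal P$. By (3.1) and elliptic regularity, $e=k^\top$ for a smooth $k$ with $Lk=0$. Lemma 2.2(ii) then gives $\int_\Sigma|e|^2=0$. Since $\mathcal P$ has index zero, $\mathcal QE$ is a complement of its range.

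By the Lyapunov–Schmidt reduction, the zeros of $\Phi$ near $(g_0,\gamma_0)$ correspond to those of a smooth map $\varphi(x,\gamma)\in\mathbb R^d$, where $x$ ranges over a closed ball in $\mathbb R^d$. At a zero, $\partial_g\Phi$ is invertible exactly when $\partial_x\varphi$ is. After shrinking the neighborhoods, $\partial_\gamma\varphi|_E$ is invertible throughout.

Let $\gamma$ be smooth and near $\gamma_0$. By Sard's theorem, zero is a regular value of $\varphi(\cdot,\gamma+e)$ for almost all small $e\in E$. The set of $\gamma$ for which zero is a critical value is relatively closed, because the ball is compact. This set is therefore nowhere dense among smooth metrics.

Now let $g$ be a smooth solution near $g_0$ with a nontrivial zero mode $h$. As in Proposition 3.4, we may assume that $W(g)=0$. The operator $X\mapsto W'_g(\mathcal L_Xg)$ is close to $\Delta+\lambda$, so we can add a trivial mode to arrange $W'_g(h)=0$. Then $h$ is a nonzero element of $\ker\partial_g\Phi$. Hence $g^\top$ lies in the nowhere dense set just found.

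The space of smooth solutions with $T>0$ is second countable, so countably many such neighborhoods cover it. Outside a meager set of boundary metrics, every such solution therefore has $\mathcal K=0$. Proposition 3.4 finishes the proof. ∎

**Proof of Theorem 1.3(b).** We compare zero modes on nested domains, a device used for other boundary data in [3].

Suppose that $\mathcal K(M_{t_j})\ne0$ for a sequence $t_j\to t_*$ with $t_j\ne t_*$. Choose zero modes $h_j$ with $\beta h_j=0$ and $\|h_j\|_{L^2}=1$. Identify the domains by a smooth family of diffeomorphisms. The elliptic estimates from Proposition 3.2 are uniform in $t$, so a subsequence converges smoothly to a zero mode $h_*\neq0$ on $M_{t_*}$ with $\beta h_*=0$. This mode is nontrivial by Lemma 2.1.

Normalize all these modes as in Section 2, which preserves the convergence, and put $B=B_{h_*}$. Of the two modes $h_j$ and $h_*$, let $h$ be the one on the smaller domain and $k$ the other. The mode $k$ vanishes at distance $|t_j-t_*|$ outside the smaller domain. On the boundary of that domain we thus have
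$$
B_h=B+o(1),\qquad k^\top=-|t_j-t_*|\,(B+o(1)).
$$
Apply Lemma 2.2(ii), divide by $|t_j-t_*|$ and pass to the limit. This gives
$$
\int_{\partial M_{t_*}}\big(|B|^2-(\operatorname{tr}B)^2\big)=0 .
$$
By Lemma 2.2(i), $H|\operatorname{tr}B|=|\langle A,B\rangle|\le|A||B|$. Since $H>|A|$, it follows that $B=0$. Then $h_*$ is trivial by Lemma 2.2(iii), a contradiction. So $\mathcal K(M_t)=0$ for all but finitely many $t$, and Proposition 3.4 applies. ∎

## 5. Presence of zero modes

Two known constructions show the role of the hypotheses. The first is classical for surfaces, and it rests on the same reflection across a flat piece of the boundary as [11, Theorem 5.1]. The second is York's black hole in a cavity [21].

**Proposition 5.1.** *Problem (1.1) is not well posed at the following metrics:*

*(a) a compact Euclidean domain whose boundary contains an open piece of a hyperplane, in which case $\dim\mathcal K=\infty$;*

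*(b) a certain Ricci-flat metric on $D^2\times S^2$ with strictly convex boundary.*

*Proof.* (a) Let $f\ne0$ be smooth and compactly supported in the flat piece, and extend $f\nu$ to a vector field $X$ on $M$. The flat metrics $g_s=(\mathrm{id}+sX)^*g_0$ induce the boundary metrics $\gamma_0+s^2df\otimes df$, which are even in $s$. On the flat piece their second fundamental forms are
$$
-s\,(1+s^2|df|^2)^{-1/2}\,\bar\nabla^2f ,
$$
which are odd in $s$. So for small $s\neq0$, the metrics $g_s$ and $g_{-s}$ are inequivalent solutions with the same data. The derivative at $s=0$ is a zero mode with $A'=-\bar\nabla^2f$, and this tensor determines $f$.

(b) For $0<a<1$, consider the Riemannian Schwarzschild metric
$$
(1-a/r)\,d\tau^2+(1-a/r)^{-1}dr^2+r^2g_{S^2},\qquad a\le r\le1,\quad \tau\in\mathbb R/4\pi a\mathbb Z .
$$
Its boundary is strictly convex. The boundary metric is the product of the unit sphere and a circle of length $4\pi a\sqrt{1-a}$. This length has a strict maximum at $a=2/3$. So there are pairs of values of $a$, arbitrarily close to $2/3$, with the same boundary metric. The two metrics in such a pair are not isometric, since their maximal curvatures differ. ∎

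Convex domains as in (a) have $T\ge0$, so the strict inequality in Theorem 1.2(a) is needed. By Proposition 3.4, the metric in (b) has a nontrivial zero mode. It also shows that the exceptional sets in Theorem 1.3 can be nonempty.

## Appendix: The Dirichlet problem in Euclidean gravity and examples

Solutions of (1.1) are the stationary points of the Euclidean gravitational action in a cavity whose wall has metric $\gamma$ [20, 21]. Up to a constant factor, $T$ is the Brown–York stress tensor of the wall. Theorem 1.2 covers the following backgrounds, whose boundaries are not umbilic.

*Flat space at positive temperature.* Let $\Omega\subset\mathbb R^3$ be a smooth convex body with principal curvatures $\kappa_1,\kappa_2>0$, and let $M=\Omega\times S^1$. The eigenvalues of $T$ are $\kappa_2$, $\kappa_1$ and $\kappa_1+\kappa_2$. So every nearby metric on $\partial\Omega\times S^1$, with or without symmetry, bounds a Ricci-flat metric.

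If the data have the static form $\sigma+N_0^2d\tau^2$, then $g_\gamma$ is invariant under the rotations and reflections of the circle. This is because $\Phi$ is equivariant and its zero is locally unique. Hence $g_\gamma=\bar g+N^2d\tau^2$. We obtain a static vacuum solution on $\Omega$ whose boundary metric $\sigma$ and boundary lapse $N_0$ can be prescribed freely near the flat data.

*Tubes.* The boundary of a thin tube about a closed connected submanifold of $\mathbb R^{n+1}$ of codimension at least three has at least two large positive principal curvatures, while the others stay bounded. Thus $T>0$, although the tube need not be convex.

*Symmetric spaces.* The theorem applies to every compact domain with smooth strictly convex boundary in an irreducible symmetric space of noncompact type. Examples are the geodesic balls of any radius in complex hyperbolic space and in spaces of higher rank.
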